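\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill\vrule height5pt width5pt\medskip}
\newcommand{\s}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\am}{am}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Interfaces in the antiferromagnetic XXZ and XYZ chains for all
Ising-like anisotropies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spin-$1/2$ XYZ chain with couplings $(J_1,J_2,1)$ for all
$|J_1|,|J_2|<1$. On a ring of odd length we determine the lowest energy at
every momentum, up to an error exponentially small in the length. The
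resulting dispersion relation of the interface is the one predicted by the
Bethe ansatz. It is flat only on the line $J_1+J_2=0$, where the model is
equivalent to the ferromagnetic XXZ chain. Off this line we prove that even
rings have a uniform spectral gap above two ground states, and that the
infinite chain has exactly two pure ground states, neither containing an
interface. For the antiferromagnetic XXZ chain, the instability of the
interface and the list of ground states had been established only for large
anisotropy.
\end{abstract}

\section{Introduction}

A domain wall in the classical Ising chain has the same energy wherever it is
placed. A quantum perturbation usually lets the wall move. Its energy then
depends on its momentum, and no state of lowest energy has the wall in a
definite region. The ferromagnetic XXZ chain is an exception. It has localized
interface ground states throughout the Ising-like regime \cite{ASW,GW}, and its
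ground states are completely known \cite{KN}.

Less is known for the antiferromagnet. Datta and Kennedy \cite{DK} studied the
Hamiltonian
\begin{equation}
H_N=\sum_{j=1}^N\left(J_1\s^1_j\s^1_{j+1}+J_2\s^2_j\s^2_{j+1}
+\s^3_j\s^3_{j+1}\right)
\label{ham}
\end{equation}
on rings of odd length, which must contain an interface. They treated the XZ
chain, $J=(J_1,J_2)=(\epsilon,0)$, and the XXZ chain, $J=(\epsilon,\epsilon)$.
Using a convergent expansion, they proved that for sufficiently small
$\epsilon\neq0$ the energy of the interface is a non-constant function of its
momentum. Matsui \cite{Mat} then proved that the infinite XXZ chain has exactly
two pure ground states, again for small $\epsilon$. Aizenman, Duminil-Copin and
Warzel \cite{ADW} constructed two N\'eel ordered ground states of the XXZ chain
for all $0<\epsilon<1$. That there are no others was expected but remained
open; see the recent account in \cite{Ryan}. The XZ chain is a free fermion
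model, and its ground states were classified by Araki and Matsui \cite{AM}.

The Bethe ansatz predicts a formula for the dispersion relation, due to des
Cloizeaux and Gaudin \cite{dCG} for the XXZ chain and to Johnson, Krinsky and
McCoy \cite{JKM} for the XYZ chain. Kozlowski \cite{Koz} made the large volume
analysis of the XXZ chain rigorous for a class of real solutions of the Bethe
equations. To identify the lowest energy at a given momentum, however, one must
control all the other eigenstates as well.

In this paper we treat the whole square $|J_1|,|J_2|<1$. We prove that the
lowest energy of the odd ring at momentum $k$ is $Ne_0+\ve(k)+O(e^{-cN})$,
where $e_0$ is the ground state energy per site and $\ve$ is the function of
\cite{JKM}. For the XXZ chain with $0<\epsilon<1$,
\[
\ve(k)=\frac4\pi\sqrt{1-\epsilon^2}\;K(\kappa)\sqrt{1-\kappa^2\sin^2k},
\]
where $K$ is the complete elliptic integral and the modulus $\kappa$ has nome
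$(1-\sqrt{1-\epsilon^2})/\epsilon$. In general $\ve$ is constant if and only if
$J_1+J_2=0$. When $J_1+J_2\ne0$ we also prove that the infinite chain has
exactly two pure ground states. Thus a stable interface exists precisely when
the model is the ferromagnetic XXZ chain in disguise.

Unlike \cite{DK}, we use integrability, namely Baxter's commuting transfer
matrices \cite{Bax1,Bax2}. We do not use the Bethe equations. Our starting
point is the inversion relation method of Stroganov \cite{Str} and Baxter
\cite{Bax2}, which Kl\"umper and Zittartz \cite{KZ} applied to the excited
states. That method assumes that a remainder term, a fused transfer matrix in
the sense of \cite{KRS}, is negligible. Estimates of this kind in the
Hilbert--Schmidt norm underlie the quasi-local charges of \cite{IMPZ}, but they
say nothing about individual eigenstates. The main new step here is a bound on
the remainder in operator norm. It yields a conserved quasi-local operator with
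integer spectrum which counts domain walls. We deform this operator into its
classical counterpart by a version of the quasi-adiabatic continuation of
\cite{HW,BMNS}.

After scaling and spin rotations, our classification covers every infinite XYZ
chain in which one coupling is strictly largest in absolute value and which is
not equivalent to the XXZ ferromagnet. We prove nothing on the boundary of the
square, which contains the critical XXZ chains.

Section \ref{inv} contains the estimate on the transfer matrix. We derive the
dispersion relation and the gap in Section \ref{disp}, and classify the ground
states in Section \ref{gs}. Section \ref{ferro} deals with the line
$J_1+J_2=0$.

\section{The XYZ transfer matrix: an inversion relation in operator norm}
\label{inv}

Let $N\ge3$, $J\in(-1,1)^2$ and $J_3=1$. We write $\s^0=1$ and
$\Sigma_\al=\s^\al\otimes\s^\al$, so that $P=\frac12\sum_{\al=0}^3\Sigma_\al$
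exchanges two spins. When $\al,\bt,\ga$ occur together in a formula and are not
summed, they denote any permutation of $1,2,3$. For real $t$ put
\[
t_3=t,\qquad t_\ga=\arcsin(J_\ga\sin t)\quad(\ga=1,2),\qquad
s_\ga=\sin t_\ga,\qquad c_\ga=\cos t_\ga ,
\]
and define a unitary matrix on $\mathbb C^2\otimes\mathbb C^2$ by
\[
R(t)=P\exp\Big(\frac i2\sum_{\ga=1}^3t_\ga\Sigma_\ga\Big)
=\sum_{\al=0}^3r_\al(t)\Sigma_\al .
\]
The transfer matrix is $T(t)=\tr_0\mathcal R(t)$, where
$\mathcal R=R_{0N}\cdots R_{01}$ and $0$ labels an auxiliary spin. These
functions are holomorphic in a strip around the real axis, locally uniformly in
$J$. The operator $S=T(0)$ is translation by one site, and $T(t)$ commutes with
the spin flip $F=\prod_j\s^1_j$. Moreover
\begin{equation}
H_N=-2i\,T(0)^{-1}T'(0),\qquad T(t+\pi)=i^NT(t).
\label{basic}
\end{equation}
The second identity follows from
$R(t+\pi)=i(\s^3\otimes1)R(t)(\s^3\otimes1)$.

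More generally, let $T[w]$ be the transfer matrix built from
$\sum_\al w_\al\Sigma_\al$. Conjugation of the auxiliary spin by a Pauli matrix
shows that $T[w]$ is unchanged if two of $w_1,w_2,w_3$ change sign. Since
$\overline{\s^\ga}=-\s^2\s^\ga\s^2$, we also have
\begin{equation}
T[w]^*=T[\bar w_0,-\bar w_1,-\bar w_2,-\bar w_3].
\label{adj}
\end{equation}
If $\sum w_\al\Sigma_\al=gP\exp(\frac i2\sum t_\ga\Sigma_\ga)$ for some $g$ and
some angles $t_\ga$, then comparing eigenvalues in the Bell basis gives
\begin{equation}
w_0^2+w_\ga^2-w_\al^2-w_\bt^2=ig^2\sin t_\ga,\qquad
2(w_0w_\ga+w_\al w_\bt)=g^2\cos t_\ga .
\label{angles}
\end{equation}
Baxter's theorem \cite[Section 10.4]{Bax2} says that, for generic $J$, the
matrices $T[w]$ for which the three numbers $w_0^2+w_\ga^2-w_\al^2-w_\bt^2$ are
proportional to $J_\ga$ commute with each other. By (\ref{adj}), (\ref{angles})
and continuity in $J$, all the $T(t)$ and $T(t)^*$ commute. So they have an
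orthonormal basis of joint eigenvectors.

Define one-site operators $L^{\al\bt}$ by
$R^{-1}(\s^\al\otimes1)R=\sum_{\bt=0}^3\s^\bt\otimes L^{\al\bt}$. Then
$L^{0\bt}=\delta_{0\bt}$. For $\al\ne0$ the left side is
$(1\otimes\s^\al)e^{it_\bt\Sigma_\bt}e^{it_\ga\Sigma_\ga}$, and so
\begin{equation}
L^{\al0}=c_\bt c_\ga\s^\al,\qquad L^{\al\al}=s_\bt s_\ga,\qquad
L^{\al\bt}=is_\bt c_\ga\,\s^\al\s^\bt .
\label{L}
\end{equation}
Let $L_j$ be this $4\times4$ matrix with its entries acting on site $j$. Let
$M_\ell$ be the block of $L_\ell\cdots L_1$ with indices in $\{1,2,3\}$,
regarded as an operator on $\mathbb C^3\otimes(\mathbb C^2)^{\otimes\ell}$. It
is the product of the corresponding blocks of the $L_j$. The identity
\begin{equation}
(\tr_0X)(\tr_0Y)=\frac12\sum_{\al=0}^3\tr_0(\s_0^\al X\s_0^\al Y),
\label{twirl}
\end{equation}
with $X=\mathcal R^{-1}$ and $Y=\mathcal R$, gives
\begin{equation}
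T(\bar t)^*\,T(t)=1+\sum_{\al=1}^3M_N^{\al\al}(t).
\label{inversion}
\end{equation}

\begin{theorem}
\label{thm1}
For every $q<1$ there are $C,c,\delta>0$ such that
$\|M_\ell(t)\|\le Ce^{-c\ell}$ for all $\ell$, all $J\in[-q,q]^2$ and all $t$
with $|\im t|\le\delta$. In particular, in this strip,
$\|T(\bar t)^*T(t)-1\|\le3Ce^{-cN}$.
\end{theorem}

Before the proof we introduce elliptic parameters. For $|J_2|\le J_1<1$ let
\begin{equation}
\nu=\sqrt{1-J_2^2},\qquad l=\frac{\sqrt{J_1^2-J_2^2}}{\nu},\qquad
\eta=\frac12\int_0^{\arccos J_2}\frac{d\phi}{\sqrt{1-l'^2\sin^2\phi}} .
\label{par}
\end{equation}
A prime denotes the complementary modulus. We write $K=K(l)$ and $K'=K(l')$,
and define $\kappa\in[0,1)$ and $\rho$ by
\begin{equation}
\frac{K(\kappa')}{K(\kappa)}=\frac\eta K,\qquad\rho=\frac{K(\kappa)}K .
\label{kappa}
\end{equation}
We have $\eta=\infty$, that is $\kappa=0$, exactly when $J_1+J_2=0$.

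Suppose that $J_1+J_2>0$. Then $0<\eta<K'$, and $2\eta<K'$ if $J_2>0$. (For
$l=0$ we have $K'=\infty$, and the functions below are trigonometric.) Put
\[
(y_1,y_2,y_3)(u)=\frac{\nu}{\sn(u,l)}\,\big(\dn(u,l),\,1,\,\cn(u,l)\big).
\]
These functions are odd, and $z=y_\ga^2+J_\ga^2$ does not depend on $\ga$. By
(\ref{par}), $(\sn,\cn,\dn)(2\eta,l')=(\nu,J_2,J_1)$. Jacobi's imaginary
transformation therefore gives
\begin{equation}
y_\ga(\pm2i\eta)=\mp iJ_\ga .
\label{special}
\end{equation}
The function $z$ is elliptic of order two with periods $2K$ and $2iK'$, and its
zeros are $\pm2i\eta$. The equation $\cot t=y_3(u)$ with $t(0)=0$ defines an
odd analytic diffeomorphism $t(u)$ of the real line. It satisfies
\begin{equation}
t(u+2K)=t(u)+\pi,\qquad t'(0)=\frac1\nu,\qquad z=\frac1{\sin^2t},\qquad
y_\ga=\frac{c_\ga}{\sin t}.
\label{tu}
\end{equation}
We use the addition and duplication formulas \cite[Chapter 22]{WW} in the form
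\begin{align}
y_\bt(u)y_\al(v)&=y_\bt(u-v)y_\ga(v)-y_\al(u-v)y_\ga(u),\label{A1}\\
(z(v)-z(u))\,y_\ga(u-v)&=y_\ga(u)y_\al(v)y_\bt(v)+y_\ga(v)y_\al(u)y_\bt(u),
\label{A2}\\
2(y_1y_2y_3)(u)\,y_\ga(2u)&=(y_\ga^2y_\al^2+y_\ga^2y_\bt^2-y_\al^2y_\bt^2)(u).
\label{A3}
\end{align}
Finally, let
\[
B(u)=\cn(\rho u,\kappa)+i\sn(\rho u,\kappa)=e^{i\am(\rho u,\kappa)} .
\]
Since $K(\kappa')=\rho\eta$, this function is holomorphic for
$-\eta<\im u<3\eta$. Its zeros there are simple and lie at
$i\eta+2K\mathbb Z$. Also
\begin{equation}
B(u+2K)=-B(u),\qquad \overline{B(\bar u)}=\frac1{B(u)}=-B(u+2i\eta).
\label{B}
\end{equation}
Hence $|B|=1$ on the edges of the strip $0\le\im u\le2\eta$, and $|B|<1$
inside it.

\medskip
\noindent{\bf Proof of Theorem \ref{thm1}: }
We have $\|M_{\ell+\ell'}\|\le\|M_\ell\|\,\|M_{\ell'}\|$. So if
$\|M_\ell\|<1/2$ for one $\ell$ at a point $(J,t)$, there is uniform
exponential decay in a neighborhood of that point, with $t$ complex. By
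periodicity and compactness, it is enough to prove that
$\|M_\ell^{\al\bt}(t)\|\to0$ for each fixed $J$ and real $t$.

We first note that $\|M_\ell^{\al\bt}\|$ does not depend on the signs of
$s_1,s_2,s_3$ in (\ref{L}). Changing all three signs reverses the off-diagonal
entries of the $3\times3$ block. This is achieved by applying
$X\mapsto\s^2X^{\rm tr}\s^2$ at every site, where $X^{\rm tr}$ is the
transpose. That map preserves the operator norm on the chain. Changing the
signs of $s_\al$ and $s_\bt$ multiplies the block on the right by the diagonal
matrix $\chi$ with $\chi_\al=\chi_\bt=-1$ and $\chi_\ga=1$. Since
$\chi L\chi=\s^\ga L\s^\ga$, each entry of $M_\ell$ is then only conjugated by
$\s^\ga$ on alternate sites and multiplied by a sign. A rotation about the
third axis exchanges $J_1$ and $J_2$. We may therefore assume that
$0\le J_2\le J_1$.

If $J_2=0$, the only entries of the block that can be nonzero are $L^{22}$,
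$L^{21}$, $L^{23}$, $L^{13}$ and $L^{31}$. All have norm at most $1$, and
$\|L^{22}\|,\|L^{31}\|\le J_1$. A contributing sequence of indices stays at $2$
for some time and then alternates between $1$ and $3$. Thus
$\|M_\ell^{\al\bt}\|\le\ell J_1^{\ell/2-1}$ for $\ell>2$.

Now let $J_2>0$. By (\ref{L}) and (\ref{tu}), the entries of the block satisfy
\[
\hat L^{\al\bt}:=\sqrt{J_\al/J_\bt}\;L^{\al\bt}=z^{-1}A_{\al\bt}\,\s^\al\s^\bt ,
\]
where $A$ is the symmetric scalar matrix with
\[
A_{\al\al}=J_\bt J_\ga,\qquad A_{\al\bt}=i\sqrt{J_\al J_\bt}\;y_\ga(u).
\]
As $2\eta<K'$, the matrix $\hat L$ is holomorphic in $u$ for $|\im u|\le\eta$.
It vanishes on $2K\mathbb Z$.

We claim that $\hat L$ is unitary on the line $\im u=-\eta$. Take $v=\bar u$ in
(\ref{A1}). By (\ref{special}),
\begin{equation}
y_\bt\bar y_\al=iJ_\bt\bar y_\ga-iJ_\al y_\ga .
\label{key}
\end{equation}
Consequently
\[
(AA^*)_{\al\bt}=J_\ga\sqrt{J_\al J_\bt}\,
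\big(iJ_\al y_\ga-iJ_\bt\bar y_\ga+y_\bt\bar y_\al\big)=0 .
\]
Squaring (\ref{key}) and using $y_\ga^2=z-J_\ga^2$ gives
\[
2J_\al J_\bt|y_\ga|^2=|z|^2+J_\al^2J_\bt^2-J_\ga^2(J_\al^2+J_\bt^2),
\]
and hence
\[
(AA^*)_{\al\al}=J_\bt^2J_\ga^2+J_\al J_\bt|y_\ga|^2+J_\al J_\ga|y_\bt|^2=|z|^2 .
\]
So $A/z$ is unitary. The operator $\hat L$ is obtained from $(A/z)\otimes1$ by
conjugating with the unitary ${\rm diag}(\s^1,\s^2,\s^3)$. This proves the
claim.

It follows that the entries
$\hat M_\ell^{\al\bt}=\sqrt{J_\al/J_\bt}\,M_\ell^{\al\bt}$ of
$\hat L_\ell\cdots\hat L_1$ have norm at most $1$ on $\im u=-\eta$. Replacing
$u$ by $-u$ reverses the off-diagonal entries of $\hat L$. By the transposition
argument above, the same bound holds on $\im u=\eta$. The function
$B(u+i\eta)^{-\ell}\hat M_\ell^{\al\bt}(u)$ is holomorphic and $4K$-periodic in
the strip between these lines. The maximum principle gives
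\[
\|M_\ell^{\al\bt}\|\le\sqrt{J_\bt/J_\al}\;|B(u+i\eta)|^\ell ,
\]
and $|B(u+i\eta)|<1$ for real $u$. \qed

\section{Interfaces in the antiferromagnetic XYZ chain}
\label{disp}

Following \cite{DK}, we use the generalized translation $\tilde S=FS$, which
fixes both N\'eel configurations. For odd $N$ its eigenvalues are $e^{-ik}$
with $k\in\frac\pi N\mathbb Z$. Let $E_1^N(k)$ be the lowest eigenvalue of
$H_N$ in the corresponding eigenspace, and let
$e_0=\lim_NN^{-1}\min{\rm spec}\,H_N$. For $|J_2|\le J_1<1$ define, using
(\ref{par}) and (\ref{kappa}),
\begin{equation}
\ve_J(k)=2\nu\rho\sqrt{1-\kappa^2\sin^2k}.
\label{eps}
\end{equation}
Extend the definition to the whole square by
$\ve_{(J_2,J_1)}=\ve_{(J_1,J_2)}$ and $\ve_{-J}(k)=\ve_J(k+\pi/2)$. The function
$\ve=\ve_J$ is analytic, and it is constant if and only if $J_1+J_2=0$.

\begin{theorem}
\label{thm2}
For every $J\in(-1,1)^2$ there are $C,c>0$ such that the following hold.

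(a) For all odd $N$ and all $k\in\frac\pi N\mathbb Z$,
\[
\big|E_1^N(k)-Ne_0-\ve(k)\big|\le Ce^{-cN}.
\]

(b) For even $N$, the lowest eigenvalue of $H_N$ in each of the sectors
$F=\pm1$ is within $Ce^{-cN}$ of $Ne_0$.

(c) If $J_1+J_2\ne0$, there is $\Gamma>0$ such that for all large even $N$ the
remaining eigenvalues of $H_N$ exceed $Ne_0+\Gamma$.
\end{theorem}

In \cite{DK} the dispersion relation is defined as the limit of
$E_1^{N+1}(k)-E_0^N(k)$ over even $N$. Here $E_0^N$ takes the two values in
(b), and both terms are extended to real $k$ by trigonometric interpolation.
Our errors are exponentially small and $\ve$ is analytic, so this limit exists
and equals $e_0+\ve(k)$. For the XZ chain, Landen's transformation turns
(\ref{eps}) into $2\sqrt{1+\epsilon^2+2\epsilon\cos2k}$, in agreement with the
first order term found in \cite{DK}.

\medskip
\pf We assume here that $J_1+J_2\ne0$, and treat the remaining case in Section
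\ref{ferro}. We may take $N$ large.

\medskip\noindent{\it Step 1: counting domain walls.}
Let $d_j=\frac12(1+\s^3_j\s^3_{j+1})$, and let $D_N=\sum_jd_j$ be the classical
number of walls on the ring. By Theorem \ref{thm1}, $T(t)$ is invertible for
real $t$ along the whole segment of couplings $\lambda J$, $0\le\lambda\le1$.
On this segment define
\begin{equation}
\hat D_N=\frac N2+\frac1{\pi i}\int_0^\pi T(t)^{-1}T'(t)\,dt .
\label{Dhat}
\end{equation}
By (\ref{basic}), its eigenvalue on a joint eigenvector is an integer
$n\equiv N\pmod2$. So $\hat D_N$ is self-adjoint, commutes with $H_N$, $S$ and
$F$, and satisfies $e^{2\pi i\hat D_N}=1$. At $\lambda=0$ we have
$T(t)=S\exp(\frac{it}2\sum_j\s^3_j\s^3_{j+1})$, and hence $\hat D_N=D_N$.

Put
\begin{equation}
X_N(\lambda)=\frac1{2\pi}\int_0^{2\pi}(x-\pi)\,e^{ix\hat D_N}
(\partial_\lambda\hat D_N)\,e^{-ix\hat D_N}\,dx .
\label{X}
\end{equation}
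Differentiating $e^{2\pi i\hat D_N}=1$ shows that the diagonal blocks of
$\partial_\lambda\hat D_N$ in the eigenspaces of $\hat D_N$ vanish. Evaluating
(\ref{X}) on the other blocks gives
$i[\hat D_N,X_N]=\partial_\lambda\hat D_N$. Solve
$\partial_\lambda V=-iX_NV$ with $V(0)=1$, and let $V_N=V(1)$. Then $V_N$ is
unitary, commutes with $S$ and $F$, and at the coupling $J$
\begin{equation}
V_N^*\hat D_NV_N=D_N .
\label{conj}
\end{equation}
This gives the multiplicities that we need. For even $N$ the space
$\{\hat D_N=0\}$ is two-dimensional, with one vector for each value of $F$. For
odd $N$ the $2N$ configurations with one wall form a single orbit of
$\tilde S$. So the space $\{\hat D_N=1\}$ contains exactly one state for each
$k$.

\medskip\noindent{\it Step 2: continuation to a strip.}
Steps 2 to 4 concern only the eigenvalues of $H_N$, $\hat D_N$ and
$S^2=\tilde S^2$. These are unaffected by rotations about the third axis, so we
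may assume that $|J_2|\le|J_1|$. Let $\varsigma$ be the sign of $J_1$. We use
the elliptic parameters of $\varsigma J$.

Suppose first that $\varsigma=1$. With $a=-i\eta$, $v=u+a$ and modulus $l$,
consider Baxter's weights
\[
w(u)=\Big(\frac{\sn v}{\sn a},\ \frac{\dn v}{\dn a},\ 1,\ \frac{\cn v}{\cn a}\Big).
\]
As $\eta<K'$, they are holomorphic in a neighborhood of the strip
$\mathbb S=\{0\le\im u\le2\eta\}$. We have $w_\ga/w_0=y_\ga(v)/y_\ga(a)$. Put
$\xi=w_0^2\,(z(a)-z(v))/(y_1y_2y_3)(a)$. Then (\ref{A2}), (\ref{A3}) and
(\ref{special}) give
\[
w_0w_\ga+w_\al w_\bt=\xi\,y_\ga(u),\qquad
w_0^2+w_\ga^2-w_\al^2-w_\bt^2=2iJ_\ga\,\xi .
\]
Near $u=0$ the matrix $\sum w_\al\Sigma_\al$ is close to $2P$, so it has the
form considered in (\ref{angles}) with small angles. Their tangents are
$J_\ga/y_\ga(u)$. By (\ref{tu}) they are the angles that define $R(t(u))$.
Hence $r(t(u))=r_2(t(u))\,w(u)$ near $0$, and by analyticity for all real $u$.

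A computation in the Bell basis gives
\[
2e^{it/2}r_2(t)=\cos\frac{t_1+t_2}2-ie^{it}\sin\frac{t_1-t_2}2 .
\]
The right side has period $\pi$. Its real part is positive, because
$\cos^2\frac{t_1+t_2}2-\sin^2\frac{t_1-t_2}2=c_1c_2>0$. Therefore
$g(u)=1/r_2(t(u))$ is analytic on the real line, and its argument increases by
$\pi/2$ over an interval of length $2K$. Also $g(0)=2$,
$g(-u)=\overline{g(u)}$ and $g(u+2K)=ig(u)$. We conclude that
\[
\tilde T(u)=g(u)^NT(t(u))=T[w(u)]
\]
extends holomorphically to $\mathbb S$.

Changing $J$ to $-J$ replaces $R$ by $(1\otimes\s^3)R(\s^3\otimes1)$, which
reverses the order of the four weights. So for $\varsigma=-1$ the same holds
with the same $g$, and with $\tilde T=T[w_3,w_2,w_1,w_0]$.

The substitution $u\to\bar u+2i\eta$ is $v\to\bar v$. It sends $w$ to
$(-\bar w_0,\bar w_1,\bar w_2,\bar w_3)$. By (\ref{adj}), in both cases
\begin{equation}
\tilde T(\bar u+2i\eta)=(-\varsigma)^N\,\tilde T(u)^*,\qquad
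\tilde T(u+2K)=(-1)^N\tilde T(u).
\label{cross}
\end{equation}

\medskip\noindent{\it Step 3: factorization of the eigenvalues.}
Fix a joint eigenvector. Denote the eigenvalues of $T(t)$, $\tilde T(u)$,
$H_N$, $\hat D_N$ and $S^2$ by $\Lambda(t)$, $\tilde\Lambda(u)$, $E$, $n$ and
$e^{-2ik}$. All estimates below are uniform in the eigenvector.

By Theorem \ref{thm1} and (\ref{cross}), $\tilde\Lambda$ has no zeros within a
distance $\delta'$ of the edges of $\mathbb S$, where $\delta'>0$ does not
depend on $N$. By (\ref{Dhat}) and the winding of $g$, the argument of
$\tilde\Lambda$ increases by $\pi n$ along $[0,2K]$. By (\ref{cross}) it
decreases by $\pi n$ along $[0,2K]+2i\eta$. So $\tilde\Lambda$ has exactly $n$
zeros in $\mathbb S$ modulo $2K$. Write them as $i\eta+\theta_j$, with
$0\le\re\theta_j<2K$. Then
\begin{equation}
|\im\theta_j|\le\eta-\delta',
\label{away}
\end{equation}
and by (\ref{cross}) the list $\theta_1,\dots,\theta_n$ is invariant under
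complex conjugation.

For a real-valued analytic function $\phi(u)=\sum_m\phi_me^{i\pi mu/K}$ on the
real line, let
\begin{equation}
(\mathcal O\phi)(u)=\sum_{m\in\mathbb Z}\phi_m\,
\frac{e^{i\pi m(u-i\eta)/K}}{\cosh(\pi m\eta/K)} .
\label{outer}
\end{equation}
The fractions have modulus at most $2$ on $\mathbb S$. The function
$\mathcal O\phi$ is holomorphic on $\mathbb S$, has real part $\phi$ on the
real line, and satisfies
$\mathcal O\phi(\bar u+2i\eta)=\overline{\mathcal O\phi(u)}$. If $\phi$ is
even, then $\mathcal O\phi(0)=\phi(0)$. Put
\[
G=\exp(\mathcal O\log|g|),\qquad h=\mathcal O\log|\Lambda(t(\cdot))| .
\]
Then $G(0)=g(0)$. By Theorem \ref{thm1}, the function
$\log|\Lambda(t)|=\frac12\log\big(\overline{\Lambda(\bar t)}\Lambda(t)\big)$
extends to a fixed strip, where it is $O(e^{-cN})$. Its Fourier coefficients in
$u$ are thus $O(e^{-cN-c'|m|})$. Hence $h$ and $h'$ are $O(e^{-cN})$ on
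$\mathbb S$.

Divide $\tilde\Lambda$ by $G^Ne^h\prod_jB(u-\theta_j)$. The quotient is
holomorphic, $2K$-periodic and free of zeros in $\mathbb S$. By (\ref{B}) and
(\ref{cross}) it has modulus one on both edges. It is therefore a constant
$\zeta$ of modulus one. The same two equations give
$(-1)^n\zeta=(-\varsigma)^N\bar\zeta$, that is, $\zeta^2=\varsigma^N$. For real
$u$ we have shown that
\[
\Lambda(t(u))=\zeta\,\Big(\frac{G(u)}{g(u)}\Big)^Ne^{h(u)}
\prod_{j=1}^nB(u-\theta_j).
\]
Take the logarithmic derivative and the square at $u=0$, and use
$B'/B=i\rho\dn(\rho u,\kappa)$. With (\ref{basic}) and (\ref{tu}) this gives
\begin{align}
E&=Ne_*+2\nu\rho\sum_{j=1}^n\dn(\rho\theta_j,\kappa)+O(e^{-cN}),\label{E}\\
e^{2ik}&=\varsigma^N\exp\Big(2i\sum_{j=1}^n\am(\rho\theta_j,\kappa)\Big)
+O(e^{-cN}).\label{k}
\end{align}
The constant $e_*=-2i\nu\,(\log(G/g))'(0)$ is real, since $|G/g|=1$ on the real
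line. It depends neither on $N$ nor on the eigenvector.

\medskip\noindent{\it Step 4: the lowest state at each momentum.}
The classical expansion
\[
\dn(x,\kappa)=\frac{\pi}{2K(\kappa')}\sum_{m\in\mathbb Z}
{\rm sech}\,\frac{\pi(x-2mK(\kappa))}{2K(\kappa')}
\]
shows that $\re\dn(\rho\theta,\kappa)>0$ for $|\im\theta|<\eta$. By
(\ref{away}) and compactness, there is $\Gamma>0$ such that
$2\nu\rho\re\dn(\rho\theta_j,\kappa)\ge\Gamma$ for every zero. For even $N$,
(\ref{E}) and Step 1 now show that $e_*=e_0$, and they prove (b) and (c).

Let $N$ be odd, and put $\mathcal E(p)=\sqrt{1-\kappa^2\sin^2p}$. For real
$\theta$ we have $\dn(\rho\theta,\kappa)=\mathcal E(\am(\rho\theta,\kappa))$.
Since $n$ is odd, at least one $\theta_j$ is real. Set one real zero aside, and
group the others into real pairs and conjugate pairs. We claim that for each
pair the sum $e$ of the two values of $\dn$ and the sum $p$ of the two values
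of $\am$ satisfy
\begin{equation}
e\ge\kappa|\sin p| .
\label{pair}
\end{equation}
For a real pair,
$e\ge\kappa|\cos p_1|+\kappa|\cos p_2|\ge\kappa|\sin(p_1+p_2)|$. For a
conjugate pair, write $\am(\rho\theta,\kappa)=(p+ix)/2$,
$f=\dn(\rho\theta,\kappa)$ and $b=\kappa^2/2$. Then $f^2=1-b+b\cos(p+ix)$, and
\[
|f^2|^2-(b\sin^2p-\re f^2)^2
=b\sin^2p\,\big[b(\cosh x+\cos p)^2+2\kappa'^2\big]\ge0 .
\]
So $e^2=2(|f^2|+\re f^2)\ge\kappa^2\sin^2p$. As $e>0$, the claim follows.

Now $\mathcal E(p')$ is the length of the vector $(\kappa',\kappa\cos p')$, and
$|\cos(p'+p)|\le|\cos p'|+|\sin p|$. Hence
$\mathcal E(p'+p)\le\mathcal E(p')+\kappa|\sin p|$. Adding the pairs one at a
time and using (\ref{pair}), we obtain
\[
\sum_j\dn(\rho\theta_j,\kappa)\ge
\mathcal E\Big(\sum_j\am(\rho\theta_j,\kappa)\Big),
\]
with equality if $n=1$. By (\ref{E}) and (\ref{k}), every joint eigenvector has
$E\ge Ne_0+\ve(k)-O(e^{-cN})$, and those with $n=1$ have
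$E=Ne_0+\ve(k)+O(e^{-cN})$. Step 1 provides one with $n=1$ for every $k$. This
proves (a). \qed

We record what the next section needs. Let $n_0\in\{0,1\}$ be the parity of
$N$, let $\mu=\min\ve$, and put
\[
W_N=V_N^*(H_N-Ne_0)V_N .
\]
This operator commutes with $D_N$ and $\tilde S$. A real zero contributes at
least $\mu$ to (\ref{E}), so
\begin{equation}
W_N\ge n_0\mu+\Gamma(D_N-n_0)-O(e^{-cN}).
\label{bands}
\end{equation}
Up to $O(e^{-cN})$, the operator $W_N$ equals $0$ on $\{D_N=0\}$, and it equals
$\ve(k)$ on the state of momentum $k$ in $\{D_N=1\}$.

\section{Ground states of the infinite chain}
\label{gs}

Let $\mathcal A$ be the quasi-local algebra of the chain $\mathbb Z$, and
$\tau_t$ the time evolution. A state $\omega$ is a ground state if
$\omega(A^*[H,A])\ge0$ for all local $A$, where $H$ is the formal Hamiltonian.
Equivalently, $\tau_t$ is implemented in the GNS representation by a
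nonnegative Hamiltonian that annihilates the cyclic vector. The ground states
form a weak-$*$ compact convex set whose extreme points are pure states
\cite[Section 5.3.3]{BR}.

\begin{theorem}
\label{thm3}
Let $J\in(-1,1)^2$ with $J_1+J_2\ne0$. Then there are exactly two pure ground
states, and every ground state is a convex combination of them. They are
exchanged by a translation by one site, and also by the spin flip. The GNS
Hamiltonian of each has a simple eigenvalue $0$ and a spectral gap.
\end{theorem}

In particular, every ground state has period two, and none describes an
interface.

\medskip
\pf {\it Step 1: locality of $V_N$.}
Identify the ring with an interval $I_N\subset\mathbb Z$ of $N$ sites, centered
as nearly as possible at $0$. Ring operators are then elements of $\mathcal A$.
Call a sequence of ring operators $A_N$ {\it localized} if it converges in
norm, and if for every $p$ there is $C_p$ such that, for all $N$ and
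$\ell\ge1$, $A_N$ is within $C_p\ell^{-p}$ of an operator supported in
$[-\ell,\ell]$. When there is a parameter, we require continuity in it and
uniformity of these properties. A sequence of operators has a {\it localized
density} if it is the sum of the $N$ ring translates of a localized sequence.

We use the following standard consequence of the Lieb--Robinson bound
\cite[Section 3]{NSY}. {\it Suppose that a self-adjoint, possibly
time-dependent generator has a localized density. Then its forward and backward
Heisenberg evolutions map localized sequences to localized sequences, uniformly
on bounded time intervals.} Indeed, telescoping the density with partial traces
gives an interaction on the ring that decays faster than any power, uniformly
in $N$. Discard the terms not contained in $[-\ell,\ell]$. By the
Lieb--Robinson bound, this changes the evolution of an operator supported in
$[-\ell/2,\ell/2]$ by $O(\ell^{-p})$, uniformly in $N$. For fixed $\ell$ the
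truncated generator converges as $N\to\infty$. These two facts give the
statement.

We claim that $\hat D_N$ and $\partial_\lambda\hat D_N$ have localized
densities. Define $\dot L$ by
$R^{-1}(\s^\al\otimes1)R'=\sum_\bt\s^\bt\otimes\dot L^{\al\bt}$. For real $t$,
(\ref{twirl}) gives
\[
T^*T'=\sum_{j=1}^N\sum_{\al,\bt=0}^3\dot L_j^{\al\bt}\,
(L_{j-1}L_{j-2}\cdots L_{j-N+1})^{\bt\al}.
\]
If $\bt=0$, the last factor is $\delta_{\al0}$. If $\al,\bt\ne0$, it is an
entry of a translate of $M_{N-1}$, so it is $O(e^{-cN})$. If $\bt\ne0$ and
$\al=0$, it equals
\[
\sum_{\ell=1}^{N-1}\sum_{\ga=1}^3
(L_{j-1}\cdots L_{j-\ell+1})^{\bt\ga}\,L_{j-\ell}^{\ga0}.
\]
The $\ell$th term involves $\ell$ sites next to $j$, does not depend on $N$,
and is $O(e^{-c\ell})$ by Theorem \ref{thm1}. Finally
$T^{-1}T'=(T^*T)^{-1}T^*T'$, where $(T^*T)^{-1}=1+O(e^{-cN})$ is translation
invariant. Differentiating a product of $\ell$ blocks in $\lambda$ gives $\ell$
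terms. Theorem \ref{thm1} applies on both sides of the differentiated factor,
so the same exponential bounds hold for the derivative. Integrating over $t$
and taking self-adjoint parts proves the claim.

Apply the Lieb--Robinson statement to the generator $\hat D_N$ in (\ref{X}). It
shows that $X_N$ has a localized density. Applying it next to $X_N$, we see
that the limits
\[
\Phi(A)=\lim_NV_N^*AV_N,\qquad\Phi^{-1}(A)=\lim_NV_NAV_N^*
\]
exist for local $A$. They define mutually inverse automorphisms of
$\mathcal A$, which commute with translations and with the spin flip. For local
$A$ we have, in norm,
\begin{equation}
e^{itW_N}Ae^{-itW_N}\to\tau'_t(A),\qquad
\tau'_t=\Phi\circ\tau_t\circ\Phi^{-1}.
\label{dyn}
\end{equation}
A state $\omega$ is a ground state for $\tau$ exactly when
$\omega'=\omega\circ\Phi^{-1}$ is a ground state for $\tau'$.

\medskip\noindent{\it Step 2: a ground state has finitely many walls.}
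Let $\omega$ be a pure ground state. Let $\Psi$ be a normalized lowest
eigenvector of $H_N$, and put $A_i=|\Psi\rangle\langle\varphi_i|$ for an
orthonormal basis $\varphi_i$ of the ring. Let $H^+$ be the sum of the bonds of
$\mathbb Z$ that meet $I_N$, so that $\|H^+-H_N\|\le9$. Summing the
inequalities $\omega(A_i^*[H^+,A_i])\ge0$ gives
\[
\omega(H_N)\le\min{\rm spec}\,H_N+18\le Ne_0+C .
\]
By (\ref{bands}) and (\ref{conj}), $\omega(V_ND_NV_N^*)\le C'$ for all large
$N$. Keep only the terms $d_j\ge0$ with $|j|\le\ell$, let $N\to\infty$, and
then let $\ell\to\infty$. This gives $\sum_{j\in\mathbb Z}\omega'(d_j)\le C'$.

So the distribution of the $\s^3_j$ in the state $\omega'$ is carried by the
countable set of configurations with finitely many walls. It has an atom $\s$.
In the GNS representation of $\omega'$, the projections onto
$\s|_{[-\ell,\ell]}$ decrease to a nonzero projection. Any unit vector in its
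range defines the product state $\s$. The representation is irreducible, so it
is equivalent to the natural representation on $\ell^2(\mathcal C)$. Here
$\mathcal C$ is the class of configurations that differ from $\s$ at finitely
many sites.

There are four such classes, labelled by the N\'eel patterns at $\pm\infty$.
The parity $n_0$ of the number of walls is constant on each. The two classes
with $n_0=0$ each contain one N\'eel configuration. The two classes with
$n_0=1$ describe an interface.

\medskip\noindent{\it Step 3: the Hamiltonian in each class.}
Fix a class $\mathcal C$, and let $N\to\infty$ with $N\equiv n_0\pmod2$. Any
given configuration in $\mathcal C$ has, for large $N$, the same walls on the
ring $I_N$ as on $\mathbb Z$. Hence the projection $\Pi_N$ onto $\{D_N=n_0\}$,
acting on $\ell^2(\mathcal C)$, converges strongly to the projection $\Pi$ onto
the configurations with exactly $n_0$ walls.

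Let $\psi$ be such a configuration. If $n_0=0$, then
$e^{-itW_N}\psi\to\psi$. If $n_0=1$, the range of $\Pi$ has the basis
$\psi_m=\tilde S^m\psi$, $m\in\mathbb Z$. By the last statement of Section
\ref{disp}, for each fixed $m$,
\[
\langle\psi_m,e^{-itW_N}\psi\rangle\to
\frac1{2\pi}\int_0^{2\pi}e^{ikm-it\ve(k)}\,dk .
\]
The squared moduli of these limits sum to $1$. So $e^{-itW_N}\psi$ converges in
norm in this case too.

For local $A$, it follows from (\ref{dyn}) that
\[
e^{-itW_N}A\psi\to\tau'_{-t}(A)\lim_Ne^{-itW_N}\psi .
\]
The limit is continuous in $t$, and the vectors $A\psi$ are dense. Thus
$e^{-itW_N}$ converges strongly to a continuous unitary group $e^{-itW}$, which
implements $\tau'$ and commutes with $\Pi$. On the range of $\Pi$, the operator
$W$ is $0$ if $n_0=0$. If $n_0=1$, it is unitarily equivalent there to
multiplication by $\ve(k)$ on $L^2(0,2\pi)$. For any vector $\varphi$, the
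spectral measure of $W_N$ in $(1-\Pi_N)\varphi$ converges weakly to that of $W$
in $(1-\Pi)\varphi$. By (\ref{bands}),
\[
W\ge n_0\mu+\Gamma\quad\hbox{on the range of }1-\Pi .
\]

\medskip\noindent{\it Step 4: conclusion.}
The representation on $\ell^2(\mathcal C)$ is irreducible, so any Hamiltonian
implementing $\tau'$ differs from $W$ by a constant. The pure ground states in
this representation are therefore given by the eigenvectors of $W$ with
eigenvalue $\inf{\rm spec}\,W$.

If $n_0=1$, this infimum is $\mu$. It is not an eigenvalue, because $\ve$ is
analytic and not constant. If $n_0=0$, the infimum is $0$. It is a simple
eigenvalue, with the N\'eel configuration as eigenvector and a gap of at least
$\Gamma$ above it. So the pure ground states are exactly the two N\'eel product
states composed with $\Phi$. The remaining assertions follow from the
symmetries of $\Phi$ and the Krein--Milman theorem. \qed

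\section{Ferromagnetic XXZ chain}
\label{ferro}

It remains to prove Theorem \ref{thm2}(a) and (b) when $J_1+J_2=0$. We do this
by continuity, for which the constants in Section \ref{disp} must stay bounded
as $J$ approaches this line within a square $[-q,q]^2$.

Theorem \ref{thm1} is uniform on the square, and so is the size of $N$ required
in Step 1 of the proof of Theorem \ref{thm2}. The errors in (\ref{E}) and
(\ref{k}) come only from $h(0)$ and $h'(0)$. The parameters $\nu$ and $l'$ are
bounded away from zero, so $t(u)$ is holomorphic in a strip of uniform width.
The fractions in (\ref{outer}) are bounded by $2$ for every $\eta$. Hence the
bounds on $h$ and $h'$ are uniform. The Lipschitz constant of $\ve$ is bounded
as well. Finally, the proofs of (a) and (b) use only the positivity of
$\re\dn$, and not the size of $\Gamma$.

For fixed $N$ the eigenvalues are continuous in $J$, and so is $e_0$. As $J$
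tends to a point $(-\epsilon,\epsilon)$, we have $l\to0$, $\eta\to\infty$ and
$\kappa\to0$. Passing to the limit proves (a) and (b), with
\[
\ve(k)=2\sqrt{1-\epsilon^2}.
\]
This completes the proof of Theorem \ref{thm2}.

For $J=(-\epsilon,\epsilon)$, conjugation by $\s^1_j$ on the odd sites turns
(\ref{ham}) into the XXZ ferromagnet. On an odd ring one bond is left twisted,
exactly as in \cite[Section 5]{DK}. So the flat dispersion relation obtained
there for small $\epsilon$ persists, along odd $N$, for all $|\epsilon|<1$. On
this line the infinite chain has the interface ground states of \cite{ASW,GW},
which for $\epsilon=0$ are the classical ones. Together with Theorem
\ref{thm3}, this shows that for $|J_1|,|J_2|<1$ the chain has an interface
ground state if and only if $J_1+J_2=0$.

\end{document}
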